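\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\g{\gamma}
\def\ve{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{assertion}{Assertion}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip\labelsep}{\hfill$\Box$\par\medskip}

\begin{document}
\title{The limit set of a complete embedded minimal surface of finite genus in a three-manifold is a stable lamination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a complete embedded minimal surface of finite genus in a complete Riemannian three-manifold. Assuming nothing about its ends or its curvature, we show that the limit points of $M$ form a minimal lamination with stable leaves. It follows that such a surface is compact if the ambient space is the round three-sphere, and has finite topology if the ambient space is closed with positive scalar curvature.
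\end{abstract}

\section{Introduction.}

This paper treats the embedded Calabi--Yau problem for surfaces of finite genus in curved spaces. We show that if $M$ is a complete embedded minimal surface of finite genus in a complete three-manifold $N$, then the limit points of $M$ form a lamination by stable minimal surfaces. The ends of $M$ may be uncountable in number, and its curvature may be unbounded in every neighborhood of a limit point. In particular, every complete embedded minimal surface of finite genus in $\mathbb S^3$ is compact.

Colding and Minicozzi~\cite{CMcy} proved that complete embedded minimal surfaces of finite topology in $\R^3$ are proper. Meeks, P\'erez and Ros~\cite{MPR6} extended this to finite genus and countably many ends, using Euclidean flux and the asymptotics of annular ends. For general $N$, the closest result is that of Meeks and Rosenberg~\cite{MR}: the closure of $M$ is a lamination if $M$ has positive injectivity radius. They reached the same conclusion for finite topology when $N$ has nonpositive curvature or is a product. Once a lamination is available, its limit leaves are stable by a theorem of Meeks, P\'erez and Ros~\cite{MPR1}. The results in curved spaces known to us all assume finite topology, or some control of the curvature or of the injectivity radius.

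Two kinds of examples show what has to be overcome. First, hyperbolic space contains a complete embedded minimal plane that is not proper~\cite{Co}, and properly embedded minimal planar domains with a Cantor set of ends~\cite{MW}. So limit points do occur, and the ends cannot be counted in general. Second, shrinking catenoids show that the one-sided curvature estimate for disks fails for planar domains. So small necks might accumulate on the limit set, and then there is no lamination to which~\cite{MPR1} applies.

As in~\cite{MPR1}, the sheets approaching a surface are ordered. There, interpolating between them gives a globally defined vector field, and the divergence theorem then gives stability. We use a cutoff argument of similar form, for cyclic holonomy, which allows the sheets to have punctures. To know that the punctures are isolated, we exclude two configurations at small scales, called tripods and twists. This is done by blowing up at an almost smallest one, in the spirit of the chord-arc argument of~\cite{CMcy} and of Perelman's canonical neighborhood argument. Along the way we obtain a version for intrinsic balls of the structure theory of planar domains in~\cite{CM5}.

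\section{Definitions and the main theorem.}

Throughout, $N$ is a complete Riemannian three-manifold, and embedded means injectively immersed. We write $B(x,r)$ for intrinsic balls, $|\g|$ for length and $A$ for the second fundamental form. Two minimal surfaces {\it cross} if they meet transversally somewhere. If they meet without crossing, they agree near the common point.

\begin{definition}{\rm
The {\it limit set} ${\rm Lim}(M)$ of a surface $M\subset N$ consists of the limits in $N$ of sequences that leave every compact subset of $M$. We call $M$ {\it locally planar} if for each compact $K\subset N$ there is $r>0$ such that $B(x,r)$ has genus zero for all $x\in M\cap K$.}
\end{definition}

A complete surface of finite genus with compact boundary is locally planar, since it has genus zero outside a compact set.

\begin{definition}{\rm
On a two-sided minimal surface with unit normal $\nu$, put $V=|A|^2+{\rm Ric}(\nu)$. A {\it Jacobi function} is a solution of $\Delta w+Vw=0$. The surface is {\it stable} if $\int V\phi^2\le\int|\nabla\phi|^2$ for all compactly supported $\phi$.}
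\end{definition}

By logarithmic cutoff, removing a discrete set does not affect stability.

\begin{theorem}\label{main}
Let $M\subset N$ be a connected, complete, embedded, locally planar minimal surface with compact (possibly empty) boundary. Then ${\rm Lim}(M)$ is a (possibly empty) minimal lamination of $N$, and the two-sided cover of each leaf is stable. Either $M$ lies in a leaf, or its interior is disjoint from ${\rm Lim}(M)$.
\end{theorem}

The proof is completed in Section~\ref{last}. We begin with the cutoff argument. It is also related to Lemma~A.1 of~\cite{MR}.

\begin{assertion}\label{interp}
Let a two-sided minimal surface $\Sigma$ be covered by disks $O_a$. For $j\in\Z$, let $w_{a,j}$ be a positive Jacobi function on $O_a$ minus a discrete set. Suppose that there is an integer cocycle $k_{ab}$ such that $w_{a,j}/w_{b,j+k_{ab}}$ is locally constant on overlaps. Then $\Sigma$ is stable.
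\end{assertion}

\begin{proof}
Choose smooth functions $\theta_a$ with $\theta_b=\theta_a+k_{ab}$. Given a positive integer $m$, let $\chi(t)=m^{-1/2}\cos(\pi t/2m)$ for $|t|\le m$, and $\chi(t)=0$ otherwise. On $O_a$ put
\[
\chi_j=\chi(j-\theta_a),\qquad \xi_j=\nabla\log w_{a,j},\qquad \xi=\sum_j\chi_j^2\,\xi_j .
\]
Both $\xi$ and $\nabla\theta_a$ are independent of $a$. Since $\sum\chi_j^2=1$ and ${\rm div}\,\xi_j=-V-|\xi_j|^2$, away from a discrete set we have
\[
{\rm div}\,\xi+|\xi|^2+V=\sum_j\Big(2\chi_j\langle\nabla\chi_j,\xi_j-\xi\rangle-\chi_j^2|\xi_j-\xi|^2\Big)\le\sum_j|\nabla\chi_j|^2=\frac{\pi^2|\nabla\theta_a|^2}{4m^2}
\]
almost everywhere. Apply the divergence theorem to $\phi^2\xi$ and remove the discrete set by cutoff. This gives $\int V\phi^2\le\int|\nabla\phi|^2+C(\phi)m^{-2}$. Let $m\to\infty$.
\end{proof}

We shall use the following results on minimal surfaces in $\R^3$.
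\begin{description}
\item[(E1)] If the universal cover of a surface is stable, then $|A|$ is at most a constant divided by the distance to the boundary~\cite{Sc}; this also holds locally in $N$. A stable surface that is complete, or complete away from one point of $\R^3$, is flat~\cite{FS,MPR3}. A connected complete stable surface with compact boundary has finite total curvature, and so is proper~\cite{FC}.
\item[(E2)] A minimal lamination of a ball punctured at $p$, with $|A|\le C/|x-p|$, extends across $p$~\cite{MPR3}. A minimal surface of finite genus that is properly embedded in a punctured ball extends smoothly; this also holds in $N$~\cite[Corollary 2.7]{MPR5}.
\item[(E3)] A connected complete embedded surface of finite genus with compact boundary is proper if and only if it has countably many ends~\cite{CMcy,MPR6}.
\item[(E4)] Let $W$ be closed and countable. Let $L\subset\R^3-W$ be connected, embedded, nonflat and of finite genus, with injectivity radius locally bounded away from zero in $\R^3-W$. Then $\overline L$ contains no plane. (Apply~\cite[Theorem 1.4, item 6]{MPR5} to a constant sequence.)
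\item[(E5)] Disjoint proper minimal surfaces are planes~\cite{HM}. A nonflat properly embedded surface of genus zero is a helicoid, a catenoid or a Riemann example~\cite{MPR2}.
\end{description}

Two observations will be needed repeatedly. Let $D$ be a minimal disk through $p$. Let $\sigma$ be a path in an embedded minimal surface $F$ that converges to $p$ and lies strictly on one side of $D$.
\begin{description}
\item[(P1)] There is no sequence of minimal graphs over $D$, strictly on that side, that converge to $D$ and do not cross $F$. Otherwise $\sigma$ would meet one of them and then stay in it.
\item[(P2)] The bound $|A|\le C/|x-p|$ cannot hold on $F$ near $p$ if $F$ does not cross $D$ and, near $p$, its divergent paths of finite length can end only at $p$. Otherwise $\overline F\cup D$ would be a lamination near $p$ by (E2), and $\sigma$ would end in the leaf $D$.
\end{description}

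\section{Blow-up limits of planar domains.}

On a minimal surface, let $I$ be the injectivity radius. Let $\rho(y)$ be the supremum of the $r$ such that $\overline B(y,r)$ is compact and $|A|\le1/r$ on it. A loop in a small convex ball of $N$ is {\it essential} if it is not contractible in the part of the surface inside that ball. By the maximum principle the choice of ball is irrelevant. At small scales and away from the boundary, $2I(y)$ is the length of the shortest essential loop through $y$. Thus $I$ and $\rho$ are $1$-Lipschitz there.

Fix a nonprincipal ultrafilter on the natural numbers. Limits in $n$ are taken along it, and statements about the $n$-th term of a sequence are meant for a set of indices in it.

\begin{definition}{\rm
Let $M_n\subset N$ be embedded minimal surfaces of genus zero, possibly disconnected or incomplete. View them in normal coordinates centered at points of a compact subset of $N$, dilated by factors tending to infinity. Consider the sequences $y_n\in M_n$ that are bounded in $\R^3$ and are centers of compact intrinsic balls with radii tending to infinity. Give them the limit $d\in[0,\infty]$ of the intrinsic distances, and identify sequences at distance zero. The resulting space $X$ is a {\it blow-up limit}. It carries a $1$-Lipschitz map $\Phi\colon X\to\R^3$ and limit functions $I,\rho$.

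A point of $X$ is {\it regular} if $\rho>0$, {\it singular} if $I=0$, and {\it helicoidal} if $\rho=0<I$. We write $S$ for the singular set. A {\it leaf} is a component of the regular set.}
\end{definition}

The components of $X$ are complete geodesic spaces. Leaves are immersed minimally by $\Phi$, and their compact subdomains are smooth limits of domains in $M_n$. Hence leaves never cross.

We shall use the following diagonal principle. Given points $y^k\in X$ with bounded images, there is $y\in X$ at which $\Phi,I,\rho$ take their limiting values along a subsequence. The same holds for pairs of points and their distance. If $y$ is regular, it can be chosen so that compact parts of its leaf are limits of parts of the leaves through the $y^k$.

We recall the theory of embedded minimal disks~\cite{CM4,CMcy}, in the Riemannian form used in~\cite{MR,MPR4}.
\begin{description}
\item[(D1)] There is $\kappa>0$ with the following properties at small scales $r$. If $I(y)\ge r$, then the component through $y$ of the surface in the extrinsic ball of radius $\kappa r$ about $y$ is a disk in $B(y,r)$. If also $I(y')\ge r$, $d(y,y')\ge r$ and $|y-y'|\le\kappa r$, then $\rho(y)\ge\kappa r$. In particular, a helicoidal point shares its image with no other nonsingular point.
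\item[(D2)] Let $z$ be helicoidal, and let $D_n\subset M_n$ be the disks about $z$ given by (D1). Through $\Phi(z)$ passes a smooth minimal disk $D(z)$, with size and curvature bounds locally uniform in $z$. The punctured disk $D(z)-\{\Phi(z)\}$ is covered by part of a leaf that tends to $z$. In cylindrical coordinates about the normal line of $D(z)$, and for each small $s$, the set $D_n\cap\{s/2\le r\le2s,\ |x_3|\le s\}$ consists of two multivalued graphs that spiral together from bottom to top.
\item[(D3)] If the $D_n$ converge to a foliation by horizontal planes, then the curvature blows up along a vertical segment. Near it, the points of $D_n$ with vertical tangent plane form a curve. Along this curve $D_n$, rescaled by its curvature, is uniformly close to a vertical helicoid~\cite{Me,MPR4}.
\end{description}

A small universal constant $\ve>0$ will be fixed in Section~\ref{defects}.

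\begin{definition}{\rm
A {\it spiral of radius $s$} in a surface or a leaf is a multivalued graph of a function $u$ over $\{s/2\le r\le2s,\ |\theta|\le2\pi\}$, in polar coordinates on some plane, such that
\[
s^{-1}|u|+|\nabla u|+s|\nabla^2u|<\ve
\]
and its {\it core} $\{r=s,\ |\theta|\le\pi\}$ has distinct endpoints in the surface or leaf. These endpoints are then at intrinsic distance at least $s/2$.

We call $X$ {\it tame} if there is $\delta>0$ with the following two properties.
\begin{description}
\item[(T1)] To each $q\in S$ one can assign essential simple closed curves in $M_n$ that converge to $q$ with lengths tending to zero. For any three singular points at mutual distances less than $\delta$, one of the three curves separates the other two.
\item[(T2)] No spiral of radius $s<\delta$ is at distance less than $2s$ from a point where $I<\ve s$.
\end{description}}
\end{definition}

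In (T1), one of the three points lies on every path joining the other two. Therefore:
\begin{quote}
$(\star)$ The closure of a component of $X-S$ has at most two singular points in any set of diameter less than $\delta$.
\end{quote}

\begin{theorem}\label{structure}
After a rotation, a nonempty tame limit $X$ is of one of two types.
\begin{enumerate}
\item {\em Flat.} There are no helicoidal points. The closure of each leaf is mapped isometrically onto a horizontal plane, and differs from the leaf by a discrete set.
\item {\em Classical.} $X$ is connected and $S=\emptyset$. Either $\Phi$ identifies $X$ with a helicoid, a catenoid or a Riemann example, or $X$ is a {\em parking garage}. The latter means that the leaves are horizontal and that the helicoidal points form one vertical line, or two with opposite handedness. These lines are called {\em columns}.
\end{enumerate}
\end{theorem}

We prove this in five assertions, in which $X$ is tame.

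\begin{assertion}\label{dense}
Regular points are dense. For each $r>0$ and each bounded subset of $\R^3$, there is $c>0$ such that every $r$-ball centered over that set contains a point with $I\ge c$. Each singular point separates two regular points of its component of $X$.
\end{assertion}

\begin{proof}
Suppose that a small ball lies in $S$. Take a minimizing geodesic $\alpha\colon[-r,r]\to X$ in it. If $y$ is near $\alpha(0)$, then among $\alpha(-r),y,\alpha(r)$ only $y$ can separate the other two. Hence $y$ lies on $\alpha$.

For small $t$, the curves assigned to $\alpha(\pm t)$ therefore bound a compact domain in $M_n$. This domain lies in a ball of radius $2t$ and contains a ball of radius $t/2$. Its area is bounded below by intrinsic monotonicity. But the divergence theorem for the position vector bounds its area by $Ct$ times the length of its boundary, which tends to zero. This contradiction and (D2) prove density.

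The uniform statement follows by a diagonal argument. Finally, each side of an essential curve reaches arbitrarily far in $X$, since otherwise it would be a disk in a convex ball. So each side contains a ball of $X$, and hence a regular point.
\end{proof}

Let $\Sigma\subset\R^3$ be an embedded minimal surface. A {\it sheet} over a disk $O\subset\Sigma$ is a continuous section $O\to X$ of $\Phi$ whose values are regular, apart from singular values on a discrete set of {\it punctures}. Sheets over $O$ are linearly ordered by the order of the approximating graphs in $M_n$. For two distinct sheets, the normalized differences of these graphs converge by the Harnack inequality. The limit is a positive Jacobi function off the punctures, unique up to a constant factor.

\begin{assertion}\label{sheets}
\begin{enumerate}
\item If $\Sigma$ contains no image of a helicoidal point, then sheets continue uniquely along all paths in $\Sigma$, preserving their order. If there are two distinct sheets over some disk, then the universal cover of $\Sigma$ is stable.
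\item If $z$ is helicoidal, then every sheet over part of $D(z)-\{\Phi(z)\}$ tends to $z$ when continued radially. Each such sheet has an immediate successor and predecessor. Continuation around $\Phi(z)$ moves all sheets by two places in the same direction.
\end{enumerate}
\end{assertion}

\begin{proof}
Continuation through regular points can stop only at a singular point $q$. By $(\star)$, no other such point is met nearby. So near $q$ the continuation covers a punctured disk. By (T2) the covering has degree one, and we may fill in the puncture. Two sheets then give a positive Jacobi function on the universal cover minus a discrete set. This proves item~1.

By (D1) and (D2), item~1 applies to $D(z)-\{\Phi(z)\}$. Suppose that a sheet tends to a point other than $z$. That point is singular by (D1), so the sheet closes up around it, as above. A small circle then lifts to a closed curve in $M_n$ that winds around the multivalued graphs of (D2). It must meet them. Since $M_n$ is embedded, it lies in one of them, which is impossible.

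Thus the sheets are the limits of those turns of the two multivalued graphs that converge to $D(z)$. One circuit moves a turn by two places. The turn in between is trapped, so it also converges to $D(z)$. This proves item~2.
\end{proof}

\begin{assertion}\label{planes}
Suppose that a leaf $Z$ is flat, or that one of its points shares its image with another regular point. Then $\Phi(Z)$ is a plane minus a closed countable set. At most two helicoidal points are ends of paths of finite length in $Z$, and if there are two, their handedness is opposite. If there are none, then $\overline Z$ is mapped isometrically onto the plane and $\overline Z-Z$ is discrete.
\end{assertion}

\begin{proof}
{\it Step 1.} The embedded surface $\Sigma_0=\Phi(Z)$ contains no image of a helicoidal point. By Assertion~\ref{sheets} its universal cover is stable. So the curvature estimate in (E1) holds on $Z$.

{\it Step 2.} Let a path of finite length in $Z$ end at a helicoidal point $z$. We claim that it eventually lies over $D(z)$. If not, it lies strictly on one side. By (P1), applied to the disks $D(z')$, helicoidal points $z'$ do not accumulate at $z$ from that side. Then $z$ is the only nearby nonregular point that this part of $Z$ can reach. Step~1 now contradicts (P2). Hence $\Sigma_0$ contains a punctured neighborhood of $\Phi(z)$ in $D(z)$.

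{\it Step 3.} Let $z_1,z_2$ be two such points. We use a genus argument from~\cite{CM5,MPR4}. Join $D(z_1)$ to $D(z_2)$ by a generic arc in $\Sigma_0$, and lift it to three consecutive sheets. In $M_n$ we obtain two disks joined by three bands.

On the boundary of each disk, the first and third bands are adjacent on one multivalued graph, and the second lies on the other. Their cyclic order is determined by the handedness and by the direction of the normal on the first band. That direction is the same at both ends. So equal handedness gives equal cyclic orders, and the union has genus one. Hence the handedness is opposite, and there are at most two such points.

{\it Step 4.} Let $\zeta$ be a point of the metric completion of $Z$ that corresponds to a singular point $q$. By Step~3 and $(\star)$, all nearby boundary points of the completion also correspond to $q$. Take any $y_k\to\zeta$, and dilate about $\Phi(q)$ so that $y_k$ is at distance one from the boundary.

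By Step~1, a pointed subsequence converges. The limit is complete away from the origin and has stable universal cover. By (E1) it covers a plane punctured at the origin, and by (T2) the degree is one. Thus every point near $\zeta$ lies on an almost flat annulus about $\Phi(q)$, of large modulus. These annuli fit together into a punctured disk that is properly embedded in a punctured ball. By (E2) it extends smoothly.

{\it Step 5.} Let $\Sigma$ be $\Sigma_0$ together with the countably many centers of the disks in Steps~2 and~4. Let $H$ be the set of at most two centers from Step~2. The surface $\Sigma$ does not cross itself, so it is embedded. It is complete, because paths in $\Sigma-H$ lift to the completion of $Z$.

A center from Step~4 is not the image of a helicoidal point $z$. Otherwise its disk would agree with $D(z)$, contrary to Assertion~\ref{sheets}(2). So sheets continue throughout $\Sigma-H$.

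If $H=\emptyset$, then the universal cover $\widetilde\Sigma$ is stable, as in Step~1. If $H\ne\emptyset$, let $\widetilde H$ be its preimage. The fundamental group of $\widetilde\Sigma-\widetilde H$ is generated by conjugates of small loops around points of $\widetilde H$. Continuation commutes with the successor map. By Assertion~\ref{sheets}(2), it therefore acts by translations on any doubly infinite sequence of consecutive sheets. Assertion~\ref{interp}, applied to the Jacobi functions of consecutive pairs, shows that $\widetilde\Sigma$ is stable.

In both cases $\Sigma$ is a plane. When $H=\emptyset$, the completion of $Z$ covers this plane, so it is isometric to it.
\end{proof}

The next statement concerns $\R^3$ alone. Its proof uses the barrier constructions of~\cite{MY,HM}.

\begin{assertion}\label{slab}
Let $U$ be an open half-space or slab. There is no connected nonflat minimal surface $L$ of genus zero, properly embedded in $U$, with the following property: outside a closed countable set $W\subset\partial U$, each point of $\partial U$ is the center of a disk that is a limit of graphs in $L$.
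\end{assertion}

\begin{proof}
Suppose that $L$ exists. Let $\Delta$ be a minimal surface with compact boundary that is properly embedded in $U$ and does not cross $L$. By (P1), its divergent paths of finite length end in $W$. This applies in particular to $L$.

If $\Delta$ is stable, then it is complete. Otherwise the closure of the set of such endpoints would have an isolated point, where (E1) contradicts (P2). Components of $\Delta$ without boundary are then planes in $U$, and cannot approach $\partial U$ without crossing $L$. By (E1), a stable $\Delta$ is therefore closed in $\R^3$.

We claim that $L$ has countably many ends. Let $C\subset U$ be a compact convex body that meets $L$, with smooth boundary transverse to $L$. Each component of $L-C$ separates the simply connected set $U-C$. Suppose that two components $E,E'$ accumulate on the same plane $P\subset\partial U$. Let $G_0$ be the side of $E$ that does not contain $E'$. Let $G_1$ be the component of $(U-C)-L$ adjacent to $E$ on the other side.

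By minimizing in an exhaustion, we find a set $G$ of locally least perimeter in $U-C$ subject to $G_0\subset G\subset G_0\cup\overline{G_1}$. The obstacles are minimal surfaces. So outside a neighborhood of $C$, the boundary $\partial G$ is a stable surface $\Delta$ as above. It therefore misses a thin cylinder in $U$ over a large disk in $P$. But that cylinder meets both $G_0$ and the far side of $E'$, which is a contradiction.

So at most one end of $L$ accumulates on each boundary plane. Every other end has a representative that is proper in $\R^3$. The claim follows from (E3). By (E3) again, $L$ is not complete.

Next, let $\g\subset L$ be a noncontractible simple closed curve. It is nonzero in $H_1(L;\Z_2)$. By Mayer--Vietoris it is nonzero in the homology of the closure of one component of $U-L$. Minimize area there, with boundaries given by an exhaustion of one side of $\g$. The limit contains a connected noncompact stable surface $\Delta_\g$ with boundary $\g$. By the above, $\Delta_\g$ is complete and has finite total curvature.

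Let a path $\sigma$ of finite length in $L$ end at $w\in P$. Suppose that such curves $\g_k$, with lengths tending to zero, converge to a point $p\in P-\{w\}$. By (E1) and (E2), the $\Delta_{\g_k}$ subconverge to a lamination that extends across $p$. Its leaf through $p$ is $P$, by the maximum principle. Thus the $\Delta_{\g_k}$ contain graphs in $U$ that converge to a disk about $w$. This contradicts (P1) for $\sigma$.

Hence the injectivity radius of $L$ is locally bounded away from zero near $P-W$. If every boundary plane is reached by a path of finite length, or if $L$ is simply connected, we have contradicted (E4).

In the remaining case, $U$ is a slab whose second plane $P'$ is not reached, and some $\Delta_\g$ exists. An end of $\Delta_\g$ is planar. Capped off by a disk inside a large $C$, it separates $P$ from $P'$. So the component of $L-C$ that accumulates on $P'$ does not accumulate on $P$. It is therefore complete, and it is proper by (E3). This is a contradiction.
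\end{proof}

\begin{assertion}\label{nonflat}
If $X$ has a nonflat leaf $L$, then $X=L$ is a helicoid, a catenoid or a Riemann example.
\end{assertion}

\begin{proof}
By Assertion~\ref{planes}, $\Phi$ embeds $L$, and $L$ has genus zero. The planes that contain flat leaves are parallel. They contain the images of all helicoidal points, since the leaf in (D2) is not mapped injectively. As $L$ crosses none of them, it lies in a component $U$ of the complement of the closure of their union.

Let $\overline L$ be the closure of $L$ in $X$. Call a sequence {\it separated} if its mutual distances are bounded below. We claim that the images of a separated sequence in $\overline L$ cannot converge in $U$. Otherwise, by Assertion~\ref{dense}, we can move its points slightly so that $I\ge c$ on them. Then (D1) bounds $\rho$ from below along a subsequence. The diagonal principle gives two regular points with the same image in $U$, contrary to Assertion~\ref{planes}.

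Thus $\Phi|_{\overline L}$ is proper over $U$. The points of $\overline L-L$ over $U$ are singular, and they are discrete by $(\star)$. By (E2), $L$ extends to a surface $\widehat L$ of genus zero that is properly embedded in $U$.

Suppose that $L$ accumulates on a plane $P\subset\partial U$. We claim that $L$ contains a separated sequence with $I\ge c$ whose images converge to a point of $P$.

First let $q$ be an isolated point of $\overline L-L$ over $P$. No small closed ball about $q$ in $\overline L$ is compact. Otherwise (E2) would extend it across $\Phi(q)$, against the maximum principle. So every such ball contains a separated sequence. A helicoidal point of $\overline L$ over $P$ is isolated in $\overline L-L$ by (D1) and (D2), and $I$ is bounded below near it. This proves the claim if there is such a point.

If there is none, then the points of $\overline L-L$ near $P$ are singular and obey $(\star)$. Take a sequence in $L$ whose images converge to a point of $P$. Either it has a separated subsequence, or it accumulates at a point $q$ as above. In both cases we obtain a separated sequence. By $(\star)$, its points can be moved slightly to become centers of balls of a fixed radius contained in $L$. Assertion~\ref{dense} then proves the claim.

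By (D1), $\rho$ is bounded below on the tail of this sequence. The diagonal principle gives a leaf that is a limit of parts of $L$ and touches $P$ from one side. This leaf is flat, so by Assertion~\ref{planes} it covers $P$ minus a closed countable set. Enlarge $U$ by discarding any boundary plane on which $L$ does not accumulate. Then $\widehat L$ contradicts Assertion~\ref{slab}.

So $\widehat L$ is proper in $\R^3$, and the same holds for every nonflat leaf. By (E5) and Assertion~\ref{planes}, there is no other leaf. Hence there are no helicoidal points, and $S=\emptyset$ by Assertion~\ref{dense}. Now (E5) applies to $X=L$.
\end{proof}

\noindent{\it Proof of Theorem~\ref{structure}.}
By Assertions~\ref{planes} and~\ref{nonflat}, we may assume that all leaves are horizontal and that there is a helicoidal point $z$. The multivalued graphs of (D2) give leaves at all nearby heights. These leaves do not close up around $z$, so each ends at a helicoidal point near $z$. Thus the $D_n$ converge locally to a foliation.

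By (D3), the helicoidal points form curves that lie over vertical open segments; we call these columns too. By (D1), the inverse of the height function on a column is Lipschitz with constant $1/\kappa$.

Suppose that a maximal column $z_t$ ends at a finite height $b$, say as $t\uparrow b$. Then $z_t$ converges to a singular point $q$. Let $Y$ be the component of $X-S$ that contains the column. By $(\star)$, $q$ is the only singular point of $\overline Y$ in some ball about $q$.

Fix $t_0<b$ close to $b$. Any other column of $Y$ that passes close to $q$ at a height in $(t_0,b)$ continues down to height $t_0$. There it avoids $D(z_{t_0})$. So it keeps a definite horizontal distance from our column. Hence the leaf in (D2) at $z_t$ contains a spiral about $z_t$ whose radius is small and independent of $t$. Since $I(z_t)\to0$, this contradicts (T2).

So columns are complete lines. By Assertions~\ref{sheets}(2) and~\ref{planes}, every leaf is attached to every column. Hence all regular points lie in one component of $X-S$. By Assertion~\ref{dense}, $X$ is connected and $S=\emptyset$. Assertion~\ref{planes} gives the number and the handedness of the columns.\hfill$\Box$

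\section{There are no small defects.}\label{defects}

We first fix the constants. A catenoid or a Riemann example whose smallest circles (its {\it waists}) have radius one is made of horizontal circles with center $(a(t),0,t)$ and radius $r(t)$, where
\[
a'=\tau r^2,\qquad (r')^2=(r^2-1)(\tau^2r^2+1),\qquad \tau\ge0,
\]
together with straight lines. The value $\tau=0$ gives the catenoid. The family is compactified at $\tau=\infty$ by the parking garage with two columns~\cite{CM5,MPR2,MPR4}.

In each of these limits, the points far from the waists lie in almost horizontal single-valued graphs. By compactness of the family and openness of the Gauss map, this holds uniformly in $\tau$. Hence there is $C_0\ge20$ with the following properties. If a catenoid or a Riemann example is scaled so that $\inf I=1$, then its waists have length less than $C_0$. Moreover, each component of $\{\rho\ge C_0\}$ projects injectively to the horizontal plane, with slope at most $1/10$. We put $\ve=1/(8C_0)$.

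\begin{definition}{\rm
Consider a connected embedded minimal surface of genus zero in $N$, at small scales. The {\it flux} $F(\g)$ of a closed curve is the integral of its unit conormal, in normal coordinates at one of its points. A {\it neck} is an essential simple closed curve $\g$ such that $|F(\g)|\ge|\g|/3$ and $I\ge|\g|/C_0$ along $\g$. A {\it defect} is one of the following.
\begin{enumerate}
\item A {\it tripod}: three disjoint necks, none of which separates the other two. They bound three disjoint sides. Its {\it size} is the sum of their lengths and the intrinsic diameter of their union.
\item A {\it twist}: a spiral of radius $s$, in normal coordinates, at intrinsic distance less than $2s$ from a point where $I<\ve s$. Its {\it size} is $s$.
\end{enumerate}}
\end{definition}

By a neck, or a twist, {\it of $X$} we mean a sequence of them in $M_n$ that stays at bounded distance from a point of $X$, and whose lengths, or sizes, have a finite positive limit.

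\begin{assertion}\label{models}
A tame limit $X$ has no twist. It has a neck if and only if it is a catenoid, a Riemann example or a garage with two columns. In that case the sets $\{x_3>t\}$ and $\{x_3<t\}$ are connected for all $t$. Every neck separates the top of $X$ from its bottom, and so do suitable simple closed curves at arbitrarily large positive and negative heights.
\end{assertion}

\begin{proof}
In a flat limit, a neck would converge into a single leaf, because $I$ is bounded below along it. Its flux would then tend to zero. The helicoid and the garage with one column have $I\equiv\infty$, so they have neither necks nor twists.

On a waist of radius one, the conormal is $(v\cos\theta,v\sin\theta,1)/\sqrt{1+v^2}$, where $v=\tau\cos\theta$. Hence $F_1+F_3\ge\int|\cos\theta|\,d\theta=4$, and $|F|\ge2\sqrt2>2\pi/3$. So waists are necks. A simple closed curve that does not separate top from bottom is homologous to a sum of loops around planar ends, and has zero flux.

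Now consider two columns at distance $h$. By (D3), in a large cylinder $M_n$ retracts to a ladder. Its two rails are the curves with vertical tangent planes. Its rungs are almost horizontal segments, and the normal points alternately up and down on them. An essential loop must come close to both rails, so $I\ge h$ on $X$. Two consecutive rungs form a loop whose length and flux both have size $2h+o(1)$. This is a neck, and it separates top from bottom.

Any closed curve of bounded length is homotopic to an edge path of bounded length in the ladder. By the isoperimetric inequality, their difference bounds a chain of bounded area. So their fluxes differ by $o(1)$. Arcs of the rails carry flux $o(1)$, since by (D3) each full turn carries flux negligible compared with its length. The flux is therefore $o(1)$ plus a fixed vector times a signed count of rungs. This count depends only on the homology class, and it vanishes on the closed curves that surround both columns. So it vanishes on simple closed curves that do not separate top from bottom. The remaining claims about top and bottom are clear in all three models.

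Finally, suppose that there is a twist of size one. Its core has $\rho\ge1/4$. Its endpoints are at intrinsic distance at least $1/2$, and their images are within $2\ve$ of each other. This is impossible in a flat limit. In a catenoid or a Riemann example, $\inf I\le\ve$. So the $1/8$-neighborhood of the core is a graph of small slope, which is again impossible. In a garage, $h\le\ve$. So the image of the core is a closed curve that winds equally around both columns. As their handedness is opposite, the core closes up, a contradiction.
\end{proof}

\begin{assertion}\label{tame}
Every singular point of a blow-up limit is a limit of necks with lengths tending to zero. If the $M_n$ have no defects of size less than some fixed $\delta>0$, then their limit is tame, and so are all further blow-ups.
\end{assertion}

\begin{proof}
Let $I(y_n)\to0$. The usual point selection gives points $p_n$ with $d(p_n,y_n)\to0$ and $I(p_n)\to0$, such that $I\ge I(p_n)/2$ on $B(p_n,R_nI(p_n))$ for some $R_n\to\infty$. Rescale these balls so that $I(p_n)=1$. Their limit has $I\ge1/2$, so it is trivially tame.

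A flat limit without singular points has $I\equiv\infty$. By Theorem~\ref{structure} and Assertion~\ref{models}, our limit therefore has a neck. This proves the first claim. With these necks as the assigned curves, the absence of small tripods gives (T1). The absence of small twists gives (T2).
\end{proof}

Assume now that a blow-up sequence and all its further blow-ups have tame limits. Let $\g_n$ be necks that converge to a point of $X$ with $|\g_n|\to0$, and let $E_n$ be a closed side of $\g_n$. Let $X^\g$ be the blow-up in which $\g_n$ has length one.

By Assertion~\ref{models}, we can choose the vertical direction of $X^\g$ so that $E_n$ contains its top. Choose a simple closed curve $\g_n'$, much higher, that separates top from bottom. Let $E_n'\subset E_n$ be its upper side. For some $a$, we have in $X^\g$:
\begin{equation}\label{heights}
x_3\le a\ \mbox{ on limits of points of }M_n-{\rm Int}(E_n),\qquad
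x_3\ge a+1\ \mbox{ on limits of points of }E_n' .
\end{equation}
We also allow the simpler case in which there is no $\g_n$, and $E_n'=E_n$ is a component of $M_n$.

\begin{assertion}\label{link}
Let $c_n\subset E_n'$ be loops that converge to a point $q\in X$ with $|c_n|\to0$. Let $\Gamma_n$ be one-cycles in $\R^3$ that lie in $M_n-{\rm Int}(E_n)$ inside a fixed ball about $\Phi(q)$. Assume that their points in this ball define points of $X$. Then the linking number of $c_n$ and $\Gamma_n$ is even.
\end{assertion}

\begin{proof}
Suppose that it is odd, and fix $\eta_n=|c_n|^{1/2}$. As long as possible, replace $c_n$ by a loop in $E'_n$ that meets it, has odd linking number, and is at most $1-\eta_n$ times as long. The loops move a total distance at most $\eta_n$. The process stops, since the compact part of $E_n'$ involved is at positive distance from $\Gamma_n$.

The final loop $c_n$ is essential. Otherwise it would bound in $E_n'$ inside a small ball, and its linking number would vanish. Also, $\Gamma_n$ meets the convex hull of $c_n$. Let $X^c$ be the blow-up in which $c_n$ has length one.

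Suppose first that $\g_n'$ stays at bounded distance from $c_n$ in this scale. If $|\g_n|/|c_n|\to\infty$, then $c_n$ gives a singular point of $X^\g$, which is impossible. If the ratio has a finite positive limit, then (\ref{heights}) keeps $\Gamma_n$ away from the convex hull of $c_n$. So the ratio tends to zero, and $X^c$ has a singular point.

If instead $\g_n'$ is infinitely far away or absent, then a point of $\Gamma_n$ in that convex hull shows that $X^c$ is disconnected. In either case $X^c$ is flat.

In either case, too, a minimizing geodesic between two points of $c_n$ can be pushed into $E_n'$ at a cost $o(1)$ in length. It splits $c_n$ into two loops, one of which has odd linking number. By our choice of $c_n$, there is no shortcut in the limit. So $c_n$ converges to an isometrically embedded circle $c\subset X^c$.

By (T1), $c$ is not contained in $S$. So it meets a leaf $Z$. It is not contained in the plane $\overline Z$. Hence an arc of $c$ outside $\overline Z$ joins two distinct punctures of $Z$. Close this arc by a path in $Z$. The resulting loop crosses a small circle around one of the punctures exactly once. That is impossible, since $M_n$ has genus zero.
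\end{proof}

\begin{theorem}\label{nodefect}
For each compact $K\subset N$ there is $\delta>0$ with the following property. Let $x\in K$ lie on an embedded minimal surface. Suppose that $r\le1$ and that $\overline B(x,r)$ is compact, misses the boundary and has genus zero. Then $B(x,r/2)$ contains no defect of size less than $\delta r$. Consequently, every nonempty blow-up limit is tame, and so is flat or classical.
\end{theorem}

\begin{proof}
Otherwise there are defects of sizes $s_n$ in such balls, with $s_n/r_n\to0$. Put $R_n=(r_n/s_n)^{1/2}$. Whenever there is a defect of less than half the current size, within a distance $R_n$ times that size, pass to it. The total displacement is $o(r_n)$. The process stops, because $I$ is bounded below on compact sets.

Rescale so that the final defect has size one, and let $M_n$ be a ball of radius $R_n/2$ about one of its points. By Assertion~\ref{tame}, the limit $X$ and all further blow-ups are tame. By Assertion~\ref{models} the defect is not a twist. So it is a tripod, with disjoint sides $E_n^1,E_n^2,E_n^3$.

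If $X$ is classical, then the lengths of the three necks are bounded below. Each of the three sides contains the top or the bottom of $X$. This is impossible, since they are disjoint.

So $X$ is flat, and the three lengths tend to zero by Assertion~\ref{models}. Form the smaller sides $(E_n^j)'$ as in (\ref{heights}). By Assertion~\ref{dense}, the limit of each contains a leaf $Z_j$. Choose a horizontal ray, starting at a point $b$, that avoids the projections of the punctures of the three leaves. Over any compact part of the ray, the leaves give three disjoint graphs in $M_n$. Label them so that the second is in the middle.

Join the first and third points over $b$ by a path $\beta_n$ of bounded length in $M_n-{\rm Int}(E_n^2)$. Choose $R$ so that $\beta_n$ projects well inside the circle of radius $R$ about $b$, and this circle avoids the punctures of $Z_2$. Let $\Gamma_n$ consist of $\beta_n$, the first and third graphs over the ray up to distance $2R$, and a vertical segment joining their ends.

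The circle lifts to a closed curve in $(E_n^2)'$ near $Z_2$. In projection, $\Gamma_n$ passes once over this curve and once under it. So their linking number is odd. Within the graph near $Z_2$, the curve is homologous to a sum of arbitrarily small circles around finitely many punctures. One of these has odd linking number with $\Gamma_n$. Letting its radius tend slowly to zero contradicts Assertion~\ref{link}.
\end{proof}

\section{The proof of the main theorem and its consequences.}\label{last}

\noindent{\it Proof of Theorem~\ref{main}.}
Define a space $X$ as before, but without rescaling. Its points are the sequences that diverge in $M$ and are bounded in $N$. Then $\Phi(X)={\rm Lim}(M)$.

Given a nonsingular point $(y_n)$, choose a much later term $y_{m(n)}$ for each $n$. We can do this so as to obtain a nonsingular point with the same image, at infinite distance from the first. By (D1), both are regular. So $X$ has no helicoidal points, and every regular point shares its image with another.

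Small balls of $X$ are limits of balls of genus zero. Theorem~\ref{nodefect} and the proof of Assertion~\ref{tame} give (T1) and (T2) inside such balls, with constants uniform over compact subsets of $N$. Regular points are dense. Indeed, blowing up slowly at the center of a ball in $S$ would give a tame limit that contradicts Assertion~\ref{dense}.

Assertion~\ref{sheets}(1) and Steps~1 and~4 of Assertion~\ref{planes} use only these local properties, together with (E1) and (E2). So they apply here. They show that the image of each leaf extends across its punctures to a complete embedded minimal surface in $N$ with stable universal cover. These surfaces have locally bounded curvature, and they cross neither each other nor $M$. The closure of their union is therefore a minimal lamination. By density, it equals ${\rm Lim}(M)$. Since $M$ crosses no leaf, the last sentence of the theorem follows.

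It remains to prove stability. The two-sided cover of a limit leaf of this lamination is stable by~\cite{MPR1}. If $M$ lies in a leaf, then all leaves are limit leaves. So let $\Sigma$ be an isolated leaf. After removing a collar of $\partial M$, we may assume that $M$ is disjoint from $\Sigma$. After pulling back to the normal bundle of the two-sided cover, we may assume that $\Sigma$ is two-sided. Choose a side from which $M$ accumulates on $\Sigma$. By density and continuation, sheets from this side exist over all of $\Sigma$.

Fix a compact domain in $\Sigma$, and a thin collar on that side containing no limit points of $M$. Cover the domain by finitely many small convex disks $O_a$. Each sheet has at most two punctures near $\overline{O_a}$. Close to them, $\rho$ is the distance to the punctures, and elsewhere $\rho$ is uniformly bounded below. Fix $\eta>0$, very small compared with this bound, with the disks, and with their nonempty double and triple overlaps.

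Consider a point of $M$ over $O_a$ with $\rho>10\eta$ and with sufficiently small height. It lies on a graph in $M$ over a neighborhood of $\overline{O_a}$ minus at most two disks of radius $\eta$. Otherwise a sequence of counterexamples would contradict the description of the sheets. Identify two such graphs when they agree away from their holes, and call the classes {\it layers}.

Layers are linearly ordered by their heights away from the holes. There are infinitely many of them. Only finitely many lie above a given one, since the collar contains no limit points. So they form a sequence $G_{a,1}>G_{a,2}>\cdots$ converging to $\Sigma$.

Over $O_a\cap O_b$, all but finitely many layers of each sequence match exactly one layer of the other, in an order-preserving way. Thus $G_{a,j}$ matches $G_{b,j+k_{ab}}$ for large $j$, where $k_{ab}$ is an integer cocycle. For $j\in\Z$, the limits of $G_{a,n+j}$ and $G_{a,n+j+1}$ are distinct sheets. Their Jacobi functions $w_{a,j}$ satisfy the hypothesis of Assertion~\ref{interp}. So the compact domain is stable, and hence so is $\Sigma$.\hfill$\Box$

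\begin{remark}{\rm
The theorem does not say that the closure of $M$ is a lamination. It allows necks of $M$ to accumulate on the leaves of ${\rm Lim}(M)$.}
\end{remark}

\begin{corollary}
Let $M\subset N$ be a connected, complete, embedded minimal surface of finite genus with compact (possibly empty) boundary.
\begin{enumerate}
\item If $N$ has positive Ricci curvature, then $M$ is proper. In particular, if $N=\mathbb S^3$, then $M$ is compact.
\item If $N$ is closed and has positive scalar curvature, then $M$ has finite topology. Its limit set is a finite union of minimal spheres and projective planes.
\item If $N$ carries a strictly convex function, as $\mathbb H^3$ and $\mathbb H^2\times\R$ do, then $M$ is compact or unbounded.
\end{enumerate}
Items 1 and 3 hold for all locally planar $M$.
\end{corollary}

\begin{proof}
A three-manifold of positive Ricci curvature contains no complete two-sided stable minimal surface~\cite{SY}. This gives item~1. A strictly convex function has no maximum on a minimal lamination. This gives item~3.

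For item~2, assume that $M$ is not compact. By stability, the leaves of ${\rm Lim}(M)$ are spheres or projective planes~\cite{FS,GL}. So they miss the interior of $M$. If there were infinitely many leaves, then infinitely many would be disjoint graphs over the two-sided cover of one of them. The connected surface $M$ could not accumulate on all of these. So there are finitely many leaves. Every end of $M$ accumulates on some side of some leaf, and it suffices to show that two ends cannot accumulate on the same side of a leaf $\Sigma$.

Let $E,F$ be disjoint representatives, of genus zero, of two such ends. A finite group acts trivially on a linearly ordered set if it preserves the order. So sheets are single-valued over the two-sided cover of $\Sigma$. Thus $E$ contains graphs converging to $\Sigma$, with holes that shrink to finitely many points. Fill the holes with small disks, to obtain closed surfaces $T_n$ in the collar. Fix small disjoint balls about the limit points of the holes.

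The end $F$ also contains graphs converging to $\Sigma$. So there is a path $\Gamma_n\subset F$ from a fixed point to a point between $T_n$ and $\Sigma$, with both endpoints outside those balls. It meets $T_n$ an odd number of times, and it misses $E$. Hence, in one of the balls, it has odd linking number with the boundary $c_n$ of a hole.

Close up the arcs of $\Gamma_n$ along the boundary of that ball. Blow up $M_n=E\cup F$ at $c_n$, so slowly that still $|c_n|\to0$. All further blow-ups are tame by Theorem~\ref{nodefect}. This contradicts Assertion~\ref{link}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{CM4} T. H. Colding and W. P. Minicozzi II, The space of embedded minimal surfaces of fixed genus in a 3-manifold I--IV, {\it Ann. of Math.} 160 (2004).
\bibitem{CMcy} T. H. Colding and W. P. Minicozzi II, The Calabi--Yau conjectures for embedded surfaces, {\it Ann. of Math.} 167 (2008).
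\bibitem{CM5} T. H. Colding and W. P. Minicozzi II, The space of embedded minimal surfaces of fixed genus in a 3-manifold V; fixed genus, {\it Ann. of Math.} 181 (2015).
\bibitem{Co} B. Coskunuzer, Non-properly embedded minimal planes in hyperbolic 3-space, {\it Commun. Contemp. Math.} 13 (2011).
\bibitem{FC} D. Fischer-Colbrie, On complete minimal surfaces with finite Morse index in three-manifolds, {\it Invent. Math.} 82 (1985).
\bibitem{FS} D. Fischer-Colbrie and R. Schoen, The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature, {\it Comm. Pure Appl. Math.} 33 (1980).
\bibitem{GL} M. Gromov and H. B. Lawson, Positive scalar curvature and the Dirac operator on complete Riemannian manifolds, {\it Publ. Math. IH\'ES} 58 (1983).
\bibitem{HM} D. Hoffman and W. H. Meeks III, The strong halfspace theorem for minimal surfaces, {\it Invent. Math.} 101 (1990).
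\bibitem{MW} F. Mart\'\i n and B. White, Properly embedded, area-minimizing surfaces in hyperbolic 3-space, {\it J. Differential Geom.} 97 (2014).
\bibitem{Me} W. H. Meeks III, Regularity of the singular set in the Colding--Minicozzi lamination theorem, {\it Duke Math. J.} 123 (2004); The limit lamination metric for the Colding--Minicozzi minimal lamination, {\it Illinois J. Math.} 49 (2005).
\bibitem{MPR1} W. H. Meeks III, J. P\'erez and A. Ros, Limit leaves of an $H$ lamination are stable, {\it J. Differential Geom.} 84 (2010); arXiv:0801.4345.
\bibitem{MPR2} W. H. Meeks III, J. P\'erez and A. Ros, Properly embedded minimal planar domains, {\it Ann. of Math.} 181 (2015).
\bibitem{MPR3} W. H. Meeks III, J. P\'erez and A. Ros, Local removable singularity theorems for minimal laminations, {\it J. Differential Geom.} 103 (2016).
\bibitem{MPR4} W. H. Meeks III, J. P\'erez and A. Ros, The local picture theorem on the scale of topology, {\it J. Differential Geom.} 109 (2018); arXiv:1505.06761.
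\bibitem{MPR5} W. H. Meeks III, J. P\'erez and A. Ros, Structure theorems for singular minimal laminations, {\it J. Reine Angew. Math.} 763 (2020); arXiv:1602.03197.
\bibitem{MPR6} W. H. Meeks III, J. P\'erez and A. Ros, The embedded Calabi--Yau conjecture for finite genus, {\it Duke Math. J.} 170 (2021); arXiv:1806.03104.
\bibitem{MR} W. H. Meeks III and H. Rosenberg, The minimal lamination closure theorem, {\it Duke Math. J.} 133 (2006).
\bibitem{MY} W. H. Meeks III and S.-T. Yau, The existence of embedded minimal surfaces and the problem of uniqueness, {\it Math. Z.} 179 (1982).
\bibitem{Sc} R. Schoen, Estimates for stable minimal surfaces in three-dimensional manifolds, {\it Ann. of Math. Stud.} 103 (1983).
\bibitem{SY} R. Schoen and S.-T. Yau, Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature, {\it Ann. of Math. Stud.} 102 (1982).
\end{thebibliography}
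\end{document}
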